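\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=27mm]{geometry}
\numberwithin{equation}{section}
\setlist[enumerate,1]{leftmargin=*,label=(\roman*)}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Ext{\operatorname{Ext}}
\newcommand\AV{\operatorname{AV}}
\newcommand\pr{\operatorname{pr}}
\newcommand\re{\operatorname{Re}}
\newcommand\U{\mathrm{U}}
\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\g{\mathfrak{g}}
\renewcommand\k{\mathfrak{k}}
\renewcommand\l{\mathfrak{l}}
\newcommand\q{\mathfrak{q}}
\renewcommand\u{\mathfrak{u}}
\newcommand\cA{\mathcal{A}}
\newcommand\cC{\mathcal{C}}
\newcommand\cE{\mathcal{E}}
\newcommand\cR{\mathcal{R}}
\newcommand\cS{\mathcal{S}}
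\newcommand\out{\mathrm{out}}
\newcommand\hotimes{\mathbin{\hat\otimes}}
\newcommand\nA{{}^n\!A}

\title{Theta lifting for admissible representations of real unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the theta correspondence for the dual pair $(\U(p,q),\U(r,s))$, including its nonvanishing, for all signatures and all irreducible admissible representations. We also show that, under a hypothesis which cannot be dropped, the full theta lift of a weakly fair cohomologically induced representation is again such a representation. This extends the results of Atobe and Ichino on tempered representations. The proofs are local and unconditional.
\end{abstract}

\maketitle

\section{Introduction}

By Howe's duality theorem \cite{howe}, the Weil representation of a real reductive dual pair attaches to each irreducible representation $\pi$ of one member a representation $\theta(\pi)$ of the other, which is irreducible or zero. The theorem does not say when $\theta(\pi)$ is nonzero, nor which representation it is. For $p$-adic unitary and symplectic--orthogonal pairs, both questions were answered by Atobe--Gan \cite{ag} for tempered $\pi$ and by Baki\'c--Hanzer \cite{bh} in general. For real groups the answers are partial; see \cite[\S 3]{sz2} for a survey.

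We consider the pair $(\U(p,q),\U(r,s))$. Put $n=p+q$ and $m=r+s$, and write $\theta_{r,s}(\pi)$ and $\Theta_{r,s}(\pi)$ for the theta lift and the full theta lift of a representation $\pi$ of $\U(p,q)$. The correspondence is completely known when one member is compact \cite{kave} and, by Paul \cite{paul1,paul2}, when $|m-n|\le1$. Li \cite{li} found the lifts of sufficiently regular discrete series; see also Cossutta \cite{cossutta} for certain cohomologically induced representations. For tempered $\pi$, Atobe \cite{atobe} derived a nonvanishing criterion from the Gan--Gross--Prasad conjecture, and Ichino \cite{ichino} identified the nonzero lifts by a global argument that depends on Arthur's multiplicity formula. Our first result covers every irreducible $\pi$ and uses neither of these tools (see Theorem \ref{t:main} for the precise form).

\begin{thm}\label{t:intro}
Assume that $k=m-n\ge0$. Call the part of a Langlands parameter whose infinitesimal character lies in $\{\frac{k-1}2,\frac{k-3}2,\dots,-\frac{k-1}2\}$ its core. Irreducible representations $\pi$ of $\U(p,q)$ and $\pi'$ of $\U(r,s)$ satisfy $\theta_{r,s}(\pi)=\pi'$ if and only if the following hold.
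\begin{enumerate}
\item Outside the cores the two parameters agree, except that the signs attached to the negative entries of the discrete part are reversed.
\item The Barbasch--Vogan tableaux of the core of $\pi'$ have exactly $k$ rows, and removing one box from each row gives those of the core of $\pi$.
\end{enumerate}
\end{thm}

Since the correspondence is symmetric, this also describes the lifts with $m<n$. Nonvanishing reduces to two inequalities (Corollary \ref{c:nonvan}). The same truncation of parameters appears in the $p$-adic formula of Lanard--M\'inguez \cite{lami}, where the Aubert--Zelevinsky involution plays the role of the tableaux.

Our second result concerns the normalized cohomologically induced representations $\nA_\q(\lambda)$ (see Theorem \ref{t:aq}).

\begin{thm}\label{t:intro2}
Assume that $k=m-n\ge0$. Let $\pi=\nA_\q(\lambda)$ be weakly fair and nonzero, with blocks of sizes $n_j$ and centers $\lambda_j$. If $n_j\le k+2|\lambda_j|$ for all $j$, then $\Theta_{r,s}(\pi)=\nA_{\q'}(\lambda')$ for explicit weakly fair data $(\q',\lambda')$. In particular, the two sides vanish together and $\Theta_{r,s}(\pi)$ is irreducible or zero.
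\end{thm}

The hypothesis always holds for (limits of) discrete series. So Theorem \ref{t:intro2} contains \cite[Theorem 4.1(i)]{ichino}, and adds to it the converse and the irreducibility of the full lift.

We now outline the proofs. Let $E_c$ (resp.~$F_c$) be the translation functor that changes an entry $c+\frac12$ of the infinitesimal character to $c-\frac12$ (resp.~$c-\frac12$ to $c+\frac12$). The main new ingredient is the following (see Proposition \ref{p:key}).

\begin{prop}
The full theta lift commutes with $E_c$ for $c\ne\frac{n-m}2$ and with $F_c$ for $c\ne\frac{m-n}2$.
\end{prop}

If $\pi$ equals its core, this determines the annihilator of $\theta_{r,s}(\pi)$, and a bound of Loke--Ma \cite{lm} then determines the associated variety. Otherwise the proposition lets us send an extreme entry of the infinitesimal character to infinity, where it can be split off by parabolic or cohomological induction. Each of these steps proves only one implication. The other follows from the conservation relation of Sun--Zhu \cite{sz}, by a counting argument in the spirit of \cite{bs}. We do not treat the other real dual pairs.

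\subsection*{Notation}
We work with $(\g,K)$-modules unless stated otherwise. The contragredient of $\pi$ is $\pi^\vee$. Infinitesimal characters of $\mathfrak{gl}_n$ are multisets of $n$ complex numbers, called entries, and $\pr_\gamma$ is the projection to the generalized infinitesimal character $\gamma$. The symbol $|z|$ is the usual absolute value.

\section{Local theta lifting}

In this section, we fix a model of the Weil representation and recall the general results that we need. Throughout, $k\ge0$ is a fixed integer, $|m-n|=k$, and
\[
\Lambda=\Z+\tfrac{k-1}2,\qquad \Sigma=\{\lambda\in\Lambda : |\lambda|<\tfrac k2\}.
\]

\subsection{Weil representations}

Let $G=\U(p,q)$ be the group of the form $\sum_{i=1}^n\epsilon_i|z_i|^2$ with $\epsilon_i=\pm1$. Let $K=\U(p)\times\U(q)$, and let $e_{ii'}$ be the matrix units of $\g=\mathfrak{gl}_n$. We use primes for $G'=\U(r,s)$. The Fock model $\omega$ is the irreducible module over the Weyl algebra in $x_{ij},\partial_{ij}$ ($1\le i\le n$, $1\le j\le m$) generated by a vector killed by $\partial_{ij}$ if $\epsilon_i=\epsilon'_j$ and by $x_{ij}$ otherwise. The Lie algebras act by
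\begin{equation}\label{eq:fock}
e_{ii'}=\sum_j x_{ij}\partial_{i'j}+\tfrac m2\delta_{ii'},\qquad
e'_{jj'}=\sum_i x_{ij}\partial_{ij'}+\tfrac n2\delta_{jj'}.
\end{equation}
Accordingly, a \emph{representation of $\U(p,q)$} will mean an ordinary one twisted by $\det^{(p+q+k)/2}$, and we suppress double covers. The Weil representation of \cite[\S 4.1]{ichino} is $\omega\otimes(\det^{m_0/2}\boxtimes\det^{n_0/2})$. To pass to that convention, add $\frac{m_0}2$ to all entries for $G$ and $\frac{n_0}2$ to all entries for $G'$.

\subsection{Theta lifts}

For $M$ of finite length put $\Theta(M)=\Theta_{r,s}(M)=(\omega\otimes M^\vee)_{\g,K}$, so that
\[
\Hom(\Theta(M),M')=\Hom(\omega,M\boxtimes M').
\]
By \cite{howe}, $\Theta(M)$ has finite length. For irreducible $\pi$, the module $\Theta(\pi)$ is zero or has a unique irreducible quotient $\theta(\pi)$. If $m=n+k$ and $\pi$ has infinitesimal character $\gamma$, then $\Theta(\pi)$ has infinitesimal character $\gamma\sqcup\Sigma$ \cite{prz}. The smooth and algebraic correspondences coincide \cite{bs}.

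Let $M^\iota$ be the twist of $M$ by $X\mapsto-{}^tX$. For irreducible $\pi$ we have $\pi^\iota\cong\pi^\vee$ \cite{adams2}. The automorphism $x_{ij}\mapsto\partial_{ij}$, $\partial_{ij}\mapsto-x_{ij}$ gives
\begin{equation}\label{eq:dual}
\Theta_{s,r}(M^\iota)=\Theta_{r,s}(M)^\iota,
\end{equation}
where $\U(r,s)$ is identified with $\U(s,r)$ by changing the sign of the form.

\subsection{The conservation relation}

Let $R_\theta$ be the set of pairs $(\pi,\pi')$ with $\theta_{r,s}(\pi)=\pi'\ne0$ and $m=n+k$, where all signatures vary. For a relation $R$, let $u_R(\sigma)$ and $d_R(\sigma)$ be the numbers of pairs in $R$ with first and second member $\sigma$, respectively. We call $R$ \emph{conservative} if, for every $\sigma$,
\[
d_R(\sigma)\le1\le u_R(\sigma)\qquad\text{and}\qquad d_R(\sigma)=1\Leftrightarrow u_R(\sigma)=1.
\]

\begin{lem}\label{l:cons}
The relation $R_\theta$ is conservative. Two conservative relations $R\subset R'$ on the same set are equal.
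\end{lem}

\begin{proof}
Let $\sigma$ be an irreducible representation of $G$. For $t\equiv n+k \bmod 2$, let $m_t$ be the least $r+s$ with $r-s=t$ and $\theta_{r,s}(\sigma)\ne0$. The lifts in the tower $r-s=t$ are nonzero from $m_t$ on. By \cite[\S 7]{sz}, we have $m_t+m_{t'}\ge2n+2$ for $t\ne t'$, with equality for some pair. So the two smallest values $m'\le m''$ satisfy $m'+m''=2n+2$. Now $d(\sigma)$ and $u(\sigma)$ count the $t$ with $m_t\le n-k$ and with $m_t\le n+k$. The first assertion follows, since $m'\le n+k$, $m''>n-k$, and $m'\le n-k$ is equivalent to $m''\ge n+k+2$.

If $(\pi,\sigma)\in R'$, then successively $d_{R'}(\sigma)=1$, $u_{R'}(\sigma)=1$, $u_R(\sigma)=1$ and $d_R(\sigma)=1$. Hence $(\pi,\sigma)\in R$.
\end{proof}

A set of representations is \emph{closed} for $R$ if it contains both or neither of the members of each pair in $R$. A conservative relation remains conservative on a closed subset.

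\section{Representations of real unitary groups}

In this section, we recall two classifications of irreducible representations and their behavior under translation.

\subsection{Cohomologically induced representations}

Let $\q=\l\oplus\u$ be the block upper triangular subalgebra with Levi subgroup $L=\prod_{j=1}^l\U(p_j,q_j)$, and put $S=\dim(\u\cap\k)$. With $\Gamma^S$ the derived Zuckerman functor, put
\[
\cR(\pi_1,\dots,\pi_l)=\Gamma^S\operatorname{pro}_\q^\g\bigl((\pi_1\boxtimes\dots\boxtimes\pi_l)\otimes\C_{\rho(\u)}\bigr).
\]
This normalization preserves infinitesimal characters.

A \emph{block} is a triple $(\lambda_j;p_j,q_j)$ with $n_j=p_j+q_j>0$ and $\lambda_j\in\Z+\frac{n_j+k}2$. Its \emph{segment} is the infinitesimal character $\{\lambda_j+\frac{n_j-1}2,\dots,\lambda_j-\frac{n_j-1}2\}\subset\Lambda$ of $\det^{\lambda_j}$. For a sequence $\cE$ of blocks, put $\nA(\cE)=\cR(\det^{\lambda_1},\dots,\det^{\lambda_l})$. This is $\nA_\q(\lambda)$ in \cite{ichino}. We call $\cE$ \emph{weakly fair} if $\lambda_1\ge\dots\ge\lambda_l$. In that case $\nA(\cE)$ is irreducible or zero \cite{matumoto,trapa}.

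\subsection{Langlands parameters}

For $a,b\in\C$ with $a+b\in\Z$, put $\chi_{a,b}(z)=(z/|z|)^{a+b}|z|^{a-b}$ and $\check\chi_{a,b}=\chi_{b,a}$. Write $I(\chi_1,\dots,\chi_d,\pi_0)$ for normalized parabolic induction from $(\C^\times)^d\times\U(p-d,q-d)$. A \emph{parameter} $(\cA,\cS)$ consists of
\begin{itemize}
\item a multiset $\cA$ of unordered pairs $\{a,b\}$ with $a+b\in\Z$, none of the form $\{a,a\}$ with $a\in\Lambda$;
\item a sequence $\cS$ of terms $(\lambda_j,\eta_j)\in\Lambda\times\{\pm\}$ with $\lambda_1\ge\lambda_2\ge\cdots$, such that $\eta_j\ne\eta_{j+1}$ whenever $\lambda_j=\lambda_{j+1}$.
\end{itemize}
Reading $(\lambda,+)$ as the block $(\lambda;1,0)$ and $(\lambda,-)$ as $(\lambda;0,1)$, we obtain the (limit of) discrete series $\pi_\cS=\nA(\cS)$. List the pairs so that $\re(a_1-b_1)\ge\dots\ge\re(a_d-b_d)\ge0$. The standard module $I(\chi_{a_1,b_1},\dots,\chi_{a_d,b_d},\pi_\cS)$ has a unique irreducible quotient $\pi(\cA,\cS)$, and every irreducible representation arises from exactly one parameter \cite{kz}. Its infinitesimal character consists of all the $a_j,b_j,\lambda_j$. We use the following standard facts.
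\begin{itemize}
\item Passing to $\pi^\vee$ negates all entries and reverses the order of $\cS$. Changing the sign of the form changes all signs in $\cS$.
\item Let $\pi_1$ be irreducible and $\chi=\chi_{a,b}$ with $\re(a-b)\gg0$. Then $I(\chi,\pi_1)$ has a unique irreducible quotient $J(\chi,\pi_1)$, which embeds in $I(\check\chi,\pi_1)$. Its parameter is that of $\pi_1$ with $\{a,b\}$ added.
\item Let the $\pi_j$ be irreducible, and suppose that the real parts of the entries of $\pi_j$ exceed those of $\pi_{j+1}$ for all $j$ (the good range). Then cohomological induction vanishes outside degree $S$, and $\cR(\pi_1,\dots,\pi_l)$ is irreducible. Its parameter is obtained by uniting the $\cA_j$ and concatenating the $\cS_j$ \cite[Chapters VIII, XI]{kv}.
\end{itemize}

\subsection{Translation functors}

Let $U=\C^n$ and $\Omega=\sum e_{ii'}\otimes e_{i'i}$. For $c\in\C$, let $E_cM$ be the generalized $c$-eigenspace of $X=-\Omega-\frac n2$ on $M\otimes U^*$. If $M$ has infinitesimal character $\gamma$, then $E_cM=\pr_{\gamma'}(M\otimes U^*)$, where $\gamma'$ is obtained by replacing one entry $c+\frac12$ by $c-\frac12$. It is zero if there is no such entry. Put $F_cM=(E_{-c}M^\iota)^\iota$. These functors are exact.

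\begin{lem}\label{l:wall}
Let $\gamma$ contain $a$ but no element of $a+\Z_{>0}$. Let $\tilde\gamma$ be obtained by replacing one $a$ by $a+1$, and put $E=E_{a+1/2}$.
\begin{enumerate}
\item If $\tilde\pi$ is irreducible with infinitesimal character $\tilde\gamma$, then $E\tilde\pi$ is irreducible or zero. It is nonzero if $a$ occurs only once in $\gamma$. Every irreducible representation with infinitesimal character $\gamma$ equals $E\tilde\pi$ for exactly one $\tilde\pi$.
\item If $E\tilde\pi\ne0$, its parameter is obtained from that of $\tilde\pi$ by replacing $a+1$ by $a$.
\end{enumerate}
\end{lem}

\begin{proof}
Here $E$ is a translation between integrally dominant weights, the second at least as singular as the first. So (i) is the Jantzen--Zuckerman translation principle \cite[Chapter VII]{kv}.

For (ii), filter $U^*$ under the parabolic subgroup. Since $a+1$ occurs only once, $E$ turns the standard module of $\tilde\pi$ into the induced representation in which $a+1$ is replaced by $a$. (If $a+1$ occurs in $\cS$ and the new sequence violates the condition on signs, the result is zero.)

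The new characters can be put in standard order by rank one steps, each across a root on which the real part of the exponent was nonnegative and has become negative. A step either exchanges neighbors $\chi_{b,c},\chi_{b',c'}$ with $\re(b-c)<\re(b'-c')$, or replaces a last character $\chi_{b,c}$ with $\re(b-c)<0$ by $\chi_{c,b}$. By \cite{sv}, the corresponding rank one induced representation is irreducible unless $b'-b,\,c-c'\in\Z_{>0}$, respectively $c-b\in\Z_{>0}$. Lowering $a+1$ creates no new strict inequality between entries congruent modulo $\Z$. So in these cases the root would have been negative before. Hence all steps are isomorphisms.

This proves (ii), unless $\tilde\pi$ contains the pair $\{a+1,a\}$ with $a\in\Lambda$. In that case $I(\chi_{a,a},\pi_\cS)$ is a sum of limits of discrete series \cite{kz}. So a nonzero $E\tilde\pi$ would be $\pi(\cA',\cS')$, where $\cA'$ is $\cA$ without that pair and $\cS'$ starts with the entry $a$. Raise this entry to get $\cS''$. Then $E$ sends the standard module of $(\cA',\cS'')$ to that of $(\cA',\cS')$, so by (i) the former contains $\tilde\pi$ as a composition factor. This is impossible, because a composition factor of a standard module cannot have a larger Langlands exponent \cite[Chapter IV]{bw}.
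\end{proof}

\subsection{Annihilators and associated varieties}\label{ss:bv}

Let $\pi$ be irreducible with all entries in $\Lambda$. By Joseph \cite{joseph}, its annihilator is encoded by a tableau $T(\pi)$ filled with these entries, weakly decreasing along rows and strictly decreasing down columns. For the simple module of highest weight $(\gamma_1,\dots,\gamma_n)-\rho$, it is the Robinson--Schensted tableau of the word $\gamma_n\cdots\gamma_1$ for the reversed order of $\Lambda$.

Identify $\xi\in(\g/\k)^*$ with the matrix $(\xi(e_{ii'}))$, an odd endomorphism of $\C^p\oplus\C^q$. If $\xi$ is nilpotent, choose homogeneous Jordan chains $0\leftarrow v_1\leftarrow\dots\leftarrow v_h$, and record each as the row of the signs of $v_1,\dots,v_h$. This gives a \emph{signed diagram}: signs alternate along rows, and rows of equal length may be permuted. Signed diagrams classify the nilpotent $K_\C$-orbits.

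\begin{thm}[{Barbasch--Vogan \cite{bv}; see \cite[Theorem 6.1]{trapa}}]\label{t:bv}
The associated variety $\AV(\pi)$ is the closure of one orbit, with signed diagram $D(\pi)$ say. The map $\pi\mapsto(T(\pi),D(\pi))$ is a bijection from the irreducible representations of $\U(p,q)$ with entries in $\Lambda$ onto the pairs consisting of a tableau and a signed diagram of signature $(p,q)$ with the same shape.
\end{thm}

\begin{rem}\label{r:garfinkle}
Garfinkle's algorithm \cite{garfinkle,trapa} computes $(T,D)$ from $(\cA,\cS)$. We recall it for convenience; the proofs do not use it. List the entries in decreasing order. Among equal entries, put first the smaller members of pairs, then the terms of $\cS$ in their order, then the larger members of pairs. Break the remaining ties so that the pairs involved are not nested. Now go through the list, skipping the larger members.
\begin{itemize}
\item At $(\lambda,\eta)$, append $\eta$ to a longest (possibly empty) row of $D$ not ending in $\eta$, and put $\lambda$ in the new box of $T$.
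\item At the smaller member $b$ of $\{a,b\}$, row-insert $a$ into $T$, and append a sign $\eta$ to a row of $D$ so that the shapes agree. Then treat $(b,-\eta)$ as above, using only rows shorter than the one just lengthened.
\end{itemize}
\end{rem}

A tableau with entries in $\Sigma$ has at most $k$ rows. If it has $k$ rows, its first column is $\Sigma$.

\begin{lem}\label{l:column}
Let $\pi,\pi'$ be irreducible with infinitesimal characters $\gamma$ and $\gamma\sqcup\Sigma$, where all entries of $\gamma$ lie in $\Sigma$. Suppose that any product of functors $E_c$ with $c\pm\frac12\in\Sigma$ kills $\pi$ if and only if it kills $\pi'$. Then $T(\pi')$ is $T(\pi)$ with the column $\Sigma$ attached on the left.
\end{lem}

\begin{proof}
The module $E_{c_h}\cdots E_{c_1}M$ is a joint generalized eigenspace of commuting elements of $U(\g)\otimes\operatorname{End}(U^{*\otimes h})$. So its vanishing depends only on the annihilator of $M$. By Duflo's theorem we may replace $\pi,\pi'$ by simple highest weight modules.

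Let $\tilde e_c$ be the Lascoux--Sch\"utzenberger crystal operator on tableaux that changes a $c+\frac12$ to $c-\frac12$. Let $L$ be a simple highest weight module with tableau $T$, and let $h$ be maximal with $E_c^hL\ne0$. Then $h$ is also maximal with $\tilde e_c^hT\ne0$, and $E_c^hL$ is a multiple of a simple module with tableau $\tilde e_c^hT$. This is \cite[\S 4.4]{bk} and \cite[Proposition 5.20]{cr}, combined with the fact that Robinson--Schensted insertion commutes with the crystal operators.

Apply such maximal powers to both modules until all $E_c$ with $c\pm\frac12\in\Sigma$ act by zero. By hypothesis the exponents are the same on the two sides. We reach two extremal tableaux whose contents differ by $\Sigma$. An extremal tableau is determined by its content, so these two differ by the column $\Sigma$. The operators $\tilde e_c$ are injective where they are nonzero, and they commute with attaching this column. The lemma follows.
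\end{proof}

\section{Statement of the main theorems}

In this section $m=n+k$.

\subsection{Setup}

Let $\pi=\pi(\cA,\cS)$. Let $\cA^0$ consist of the pairs with both members in $\Sigma$, and $\cA^\out$ of the other pairs. Cut $\cS$ into $\cS^+,\cS^0,\cS^-$ according as $\lambda>\frac k2$, $\lambda\in\Sigma$, or $\lambda<-\frac k2$. The \emph{core} of $\pi$ is
\[
\pi^0=\pi(\cA^0,\cS^0).
\]
It is a representation of some $\U(p^0,q^0)$, possibly the trivial group.

\subsection{Explicit description of theta lifts}

\begin{thm}\label{t:main}
Let $\pi=\pi(\cA,\cS)$ and $\pi'=\pi(\cA',\cS')$ be irreducible representations of $\U(p,q)$ and $\U(r,s)$. Then $\theta_{r,s}(\pi)=\pi'$ if and only if the following hold.
\begin{enumerate}
\item $\cA'^{\,\out}=\cA^\out$, $\cS'^+=\cS^+$, and $\cS'^-$ is $\cS^-$ with all signs changed.
\item $T(\pi'^0)$ has exactly $k$ rows. Deleting its first column gives $T(\pi^0)$, and deleting the last box of every row of $D(\pi'^0)$ gives $D(\pi^0)$.
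\end{enumerate}
\end{thm}

Thus $D(\pi'^0)$ is obtained by lengthening each row of $D(\pi^0)$ on the right and adding rows of length one until there are $k$ rows. The signs of the new rows are dictated by $(r,s)$. Counting signs gives the following.

\begin{cor}\label{c:nonvan}
Let $d$ be the number of pairs in $\cA^\out$ and $(p^\pm,q^\pm)$ the signature of $\cS^\pm$. Let $h_\pm$ be the number of rows of $D(\pi^0)$ ending in $\pm$. Then $\theta_{r,s}(\pi)\ne0$ if and only if
\[
r\ge d+p^++q^-+p^0+h_-\qquad\text{and}\qquad s\ge d+q^++p^-+q^0+h_+.
\]
Moreover, $\pi$ has a nonzero lift to a unitary group in $n-k$ variables if and only if $h_++h_-=k$.
\end{cor}

For example, put $\kappa=\frac{k-1}2$, and let $\pi$ be the finite-dimensional representation of $\U(1,1)$ given by a pair $\{a,b\}\subset\Sigma$ with $\kappa>a>b>-\kappa$. Its diagram has the two rows $+$ and $-$, so $\theta_{r,s}(\pi)\ne0$ exactly when $r,s\ge2$. By Remark \ref{r:garfinkle}, $\theta_{k,2}(\pi)$ has the pairs $\{\kappa,b\}$, $\{a,-\kappa\}$ and the terms $(\kappa-1,+),\dots,(-\kappa+1,+)$. So the pairs in the core need not survive.

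Next let $\cE=((\lambda_j;p_j,q_j))_{j=1}^l$ be weakly fair, with $\lambda_j>0$ exactly for $j\le u$. Put
\[
\cE'=\bigl((\lambda_1;p_1,q_1),\dots,(\lambda_u;p_u,q_u),(0;r_0,s_0),(\lambda_{u+1};q_{u+1},p_{u+1}),\dots,(\lambda_l;q_l,p_l)\bigr),
\]
where $r_0,s_0$ are chosen so that the total signature is $(r,s)$. We omit the new block if $r_0=s_0=0$, and put $\nA(\cE')=0$ if $r_0<0$ or $s_0<0$.

\begin{thm}\label{t:aq}
If $\nA(\cE)\ne0$ and $n_j\le k+2|\lambda_j|$ for all $j$, then
\[
\Theta_{r,s}(\nA(\cE))=\nA(\cE').
\]
\end{thm}

\begin{rem}
The inequality cannot be weakened for any size and center of a block. Let $\pi=\det^\lambda$ on $\U(n,0)$ with $n>k+2|\lambda|$. Then $p^\pm\ge1$, and Corollary \ref{c:nonvan} gives $\theta_{r,s}(\pi)\ne0$ for $(r,s)=(p^++k,p^-+k)$. But $\nA(\cE')=0$, because $n$ exceeds both $r$ and $s$.
\end{rem}

\begin{rem}
The nonzero weakly fair $\nA(\cE)$ make up the $A$-packets of good parity \cite{mr}. So Theorem \ref{t:aq} proves Adams' conjecture \cite{adams1} for these packets in the stated range. The case where all $n_j=1$ gives \cite[Theorem 4.1(i)]{ichino}. The remaining main results of \cite{ichino} are deduced there from that one by local arguments, so they too become independent of Arthur's multiplicity formula.
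\end{rem}

\section{Theta lifts and translation functors}

In this section $m-n$ may have either sign.

\begin{prop}\label{p:key}
For $M$ of finite length, there are natural isomorphisms
\[
\Theta(E_cM)\cong E_c\Theta(M)\quad(c\ne\tfrac{n-m}2),\qquad
\Theta(F_cM)\cong F_c\Theta(M)\quad(c\ne\tfrac{m-n}2).
\]
\end{prop}

\begin{proof}
Let $(u_i)$ and $(u_j'^*)$ be the standard bases of $U$ and $U'^*$. Define $A:\omega\otimes U\to\omega\otimes U'^*$ and $B:\omega\otimes U'^*\to\omega\otimes U$ by
\[
A(f\otimes u_i)=\sum_jx_{ij}f\otimes u_j'^*,\qquad
B(f\otimes u_j'^*)=\sum_i\partial_{ij}f\otimes u_i.
\]
By \eqref{eq:fock}, both maps commute with $\g\oplus\g'$, and
\[
BA=\Omega+\tfrac m2,\qquad AB=-\Omega'-\tfrac n2.
\]
Tensoring with $M^\vee$ and taking coinvariants gives natural maps
\[
\alpha:\Theta(M\otimes U^*)\to\Theta(M)\otimes U'^*,\qquad
\beta:\Theta(M)\otimes U'^*\to\Theta(M\otimes U^*).
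\]
On the $\g$-coinvariants of $\omega\otimes U\otimes M^\vee$ we have $\Omega_{\omega,U}+n+\Omega_{U,M^\vee}=0$. Also $\Omega_{U,M^\vee}$ is the transpose of $\Omega$ on $M\otimes U^*$. Hence
\[
\beta\alpha=\Theta(X)+\tfrac{m-n}2,\qquad \alpha\beta=X'+\tfrac{m-n}2.
\]
So $\alpha$ and $\beta$ respect the generalized eigenspaces of $\Theta(X)$ and $X'$. On those with eigenvalue $c\ne\frac{n-m}2$, both composites are invertible. This gives the first isomorphism, and the second follows from \eqref{eq:dual}.
\end{proof}

\begin{cor}\label{c:wedge}
Let $m=n+k$, and let $\pi$ be irreducible with infinitesimal character $\gamma$. Let $\gamma'$ be obtained by subtracting $1$ from $e$ entries of $\gamma$, none equal to $-\frac{k-1}2$. Then
\[
\Theta\bigl(\pr_{\gamma'}(\pi\otimes{\textstyle\bigwedge^e}U^*)\bigr)\cong
\pr_{\gamma'\sqcup\Sigma}\bigl(\Theta(\pi)\otimes{\textstyle\bigwedge^e}U'^*\bigr).
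\]
The analogous statement holds for $\bigwedge^eU$ and adding $1$ to entries different from $\frac{k-1}2$.
\end{cor}

\begin{proof}
We have $\pr_{\gamma'}(\pi\otimes U^{*\otimes e})=\bigoplus E_{c_e}\cdots E_{c_1}\pi$, summed over the orderings of a multiset $\{c_1,\dots,c_e\}$. This multiset depends only on the difference between $\gamma$ and $\gamma'$, so it is the same for $G'$. It does not contain $-\frac k2$. Hence the $e$-fold iterate of $\alpha$ is an isomorphism on this summand. It commutes with the symmetric group, because the $x_{ij}$ commute. Now take antisymmetric parts. The last statement follows from \eqref{eq:dual}.
\end{proof}

\section{Induction principles}

In this section, we split off a very large entry from a parameter. Again $m-n$ may have either sign.

\subsection{Parabolic induction}

The next proposition refines Kudla's induction principle \cite{kudla} (see \cite{paul1} for real unitary groups) when the exponent is large. Its first step is Kudla's argument.

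\begin{prop}\label{p:par}
Let $\pi_1$ be an irreducible representation of $\U(p-1,q-1)$. Let $\chi=\chi_{a,b}$, with $\re(a-b)$ sufficiently large in terms of $\pi_1,r,s$. If $\pi'=\theta_{r,s}(J(\chi,\pi_1))$ is nonzero, then $r,s>0$, the lift $\theta_{r-1,s-1}(\pi_1)$ is nonzero, and
\[
\pi'=J(\chi,\theta_{r-1,s-1}(\pi_1)).
\]
\end{prop}

\begin{proof}
We use Casselman--Wallach globalizations and the smooth Weil representation.

\emph{Step 1: $\pi'$ is a quotient of $I(\chi,\Theta_{r-1,s-1}(\pi_1))$.}
Let $V$ be the Hermitian space of $G'$. Let $P=(\C^\times\times G_1)N$ be the stabilizer in $G$ of an isotropic line, with $G_1=\U(W_1)$. In the mixed model \cite[\S 7]{gi}, $\omega$ is the space of Schwartz functions $\varphi:V\to\omega_{V,W_1}$, with the following actions.
\begin{itemize}
\item $(h\varphi)(v)=h\cdot\varphi(h^{-1}v)$ for $h\in G'$, and $G_1$ acts on the values.
\item $(z\varphi)(v)=|z|^m\varphi(\bar zv)$ for $z\in\C^\times$.
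\item The center of $N$ multiplies $\varphi(v)$ by the unitary characters of $\langle v,v\rangle$. For isotropic $v$, the group $N$ acts on $\varphi(v)$ through the Heisenberg operators of $v\otimes W_1$.
\end{itemize}
Put $\mathcal F=\omega_{V,W_1}\hotimes\pi_1^\vee\hotimes\pi'^\vee$. Since $J(\chi,\pi_1)\subset I(\check\chi,\pi_1)$, Frobenius reciprocity gives a nonzero continuous functional $\ell$ on $\mathcal F$-valued Schwartz functions on $V$. It is invariant under $G'\times G_1N$ and transforms under $\C^\times$ by $|z|^{n-1}\check\chi(z)$.

If $\ell$ were supported at $0$, it would factor through a finite jet, on which $z>0$ acts with eigenvalues $z^{m+j}$, $j\ge0$. This is impossible for large $\re(a-b)$. So $\ell$ is nonzero on $V\smallsetminus\{0\}$. There it is killed by the submersion $\langle v,v\rangle$, and hence factors through restriction to the null cone. In particular $r,s>0$.

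Let $P'=(\C^\times\times G_1')N'$ be the stabilizer of an isotropic line $\C v_0$. The cone is $G'/G_1'N'$. By Frobenius reciprocity for distributions \cite{bruhat}, on the cone we have
\[
\ell(\varphi)=\int_{G_1'N'\backslash G'}\ell_0\bigl((h\varphi)(v_0)\bigr)\,dh
\]
for a unique $G_1'N'$-invariant functional $\ell_0\ne0$ on $\mathcal F$. By uniqueness, $\ell_0$ is also invariant under $G_1$ and under the Heisenberg operators of $v_0\otimes W_1$. The Hausdorff coinvariants of $\omega_{V,W_1}$ under these operators form the Weil representation $\omega_1$ of $G_1\times G_1'$. On it $N'$ acts trivially and $\C^\times\subset P'$ acts by $|z|^{n-2}$.

We obtain a nonzero $G_1\times G_1'$-invariant functional on $\omega_1\hotimes\pi_1^\vee\hotimes\pi'^\vee$, which is $N'$-invariant in the last variable. The invariant measure on the cone is homogeneous of degree $2m-2$. So in that variable $\bar z\in\C^\times$ acts by
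\[
|z|^{(n-1)-m+(2m-2)-(n-2)}\check\chi(z)=|z|^{m-1}\chi(\bar z)^{-1}.
\]
Passing to finite vectors and applying Frobenius reciprocity, we get $\pi'^\vee\subset I(\chi^{-1},\tau^\vee)$ with $\tau=\Theta_{r-1,s-1}(\pi_1)$. This proves Step 1.

It follows that $\pi'=J(\chi,\sigma)$ for a composition factor $\sigma$ of $\tau$. Hence there is a nonzero map $I(\chi,\tau)\to I(\check\chi,\sigma)$.

\emph{Step 2: $\sigma$ is a quotient of $\tau$.}
This map gives a nonzero $P'$-equivariant functional $\ell'$ on $I(\chi,\tau)\hotimes\sigma^\vee$. Under $z>0$ it transforms with an exponent of real part $m-1-\re(a-b)$. View $\ell'$ as a distribution on the variety of isotropic lines. The $P'$-orbits are the point $\C v_0$, the set of the other isotropic lines in $v_0^\perp$ (possibly empty), and an open orbit.

Suppose that $\ell'$ vanishes on the open orbit. By Bruhat's filtration by transversal order \cite{bruhat}, we get a nonzero functional on the fiber at a point of a smaller orbit, tensored with a symmetric power of the conormal space. It is equivariant for the stabilizer of the point, up to a modulus character independent of $\chi$. We may choose the point to be fixed by $z>0$, which then acts on the conormal space by positive powers of $z$.

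At $\C v_0$, the element $z$ acts on the fiber by $z^{m-1}\chi(z)$. At a point $\C v_1$ of the second orbit, it acts on $\tau$ through the split torus of the stabilizer of $\C v_0$ in $\U(v_1^\perp/\C v_1)$. The unipotent radical of this stabilizer lifts to a subgroup of $N'$ that fixes $v_1$. This subgroup acts trivially on $\sigma^\vee$ and on the conormal space, which is spanned by $\langle\cdot,v_0\rangle$ and its conjugate. So the functional factors through a Jacquet module of $\tau$, which has finitely many exponents. In both cases the real part of the exponent of $z$ is bounded below independently of $\chi$. This is a contradiction for large $\re(a-b)$.

Thus $\ell'$ is nonzero on the open orbit. There it is integration over $N'$ followed by a $G_1'$-invariant pairing of $\tau$ and $\sigma^\vee$. Hence $\Hom(\tau,\sigma)\ne0$, and $\sigma=\theta_{r-1,s-1}(\pi_1)$.
\end{proof}

\subsection{Cohomological induction}

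For $\nu\in\Lambda$, let $\C_\nu^+$ and $\C_\nu^-$ be the characters $\det^\nu$ of $\U(1,0)$ and $\U(0,1)$.

\begin{prop}\label{p:coh}
Suppose that irreducible representations $\pi_1$ and $\pi_1'$ correspond under the theta lifting. Let $\eta=\pm$. Then $\cR(\C_\nu^\eta,\pi_1)$ and $\cR(\C_\nu^\eta,\pi_1')$ correspond for all sufficiently large $\nu\in\Lambda$.
\end{prop}

\begin{proof}
Let $G,G'$ be the enlarged groups, with $\epsilon_1=\epsilon_1'=\eta$. Let $\omega_1$ be the Fock model in the variables with $i,j\ge2$. In this proof $\q=\l\oplus\u$, $L\cap K$ and $S$ refer to $G\times G'$. Thus $\u$ is abelian, with basis $e_{1i},e'_{1j}$ for $i,j\ge2$.

The operator $t=x_{11}$ is injective on $\omega$ and commutes with $\u$. The localization $\omega_t=\omega[t^{-1}]$ is a $(\q,L\cap K)$-module. Put
\[
Q=t^{-1}\sum_{i,j\ge2}x_{i1}x_{1j}\partial_{ij}.
\]
The summands commute. Each is locally nilpotent, since at least one of $x_{i1},x_{1j},\partial_{ij}$ is an annihilation operator. So $e^Q$ is an automorphism of $\omega_t$. It commutes with $\l$, and \eqref{eq:fock} gives
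\[
e^Qe_{1i}e^{-Q}=t\partial_{i1},\qquad e^Qe'_{1j}e^{-Q}=t\partial_{1j}.
\]
On its one-variable Fock space, $\partial_{i1}$ is surjective with one-dimensional kernel if $e_{1i}$ is compact, and injective with one-dimensional cokernel otherwise. The same holds for $\partial_{1j}$. The Koszul complex therefore shows that $H_b(\u,\omega_t)=0$ for $b\ne S$, and
\[
H_S(\u,\omega_t)={\textstyle\bigwedge^S}(\u\cap\k)\otimes\C[t^{\pm1}]\otimes v\otimes\omega_1,
\]
where $v$ is the vacuum in the variables $(i,1)$ and $(1,j)$ with $i,j\ge2$.

On $\bigwedge^S(\u\cap\k)\otimes t^h\otimes v$, each $e_{ii}$ and $e'_{jj}$ with $i,j\ge2$ has weight $-\frac12$. The weights of $e_{11}$ and $e'_{11}$ are $\nu+\frac{n-1}2$ and $\nu+\frac{m-1}2$, where $\nu=h+\frac12(\eta(p-q+r-s)-1)$. Hence
\[
H_S(\u,\omega_t)=\bigoplus_{\nu\in\Lambda}(\C_\nu^\eta\boxtimes\C_\nu^\eta\boxtimes\omega_1)\otimes\C_{\rho(\u)},
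\]
and $t$ increases $\nu$ by one.

A nonzero map $f:\omega_1\to\pi_1\boxtimes\pi_1'$ now induces maps
\[
f_\nu:H_S(\u,\omega_t)\to Z_\nu=(\C_\nu^\eta\boxtimes\C_\nu^\eta\boxtimes\pi_1\boxtimes\pi_1')\otimes\C_{\rho(\u)}.
\]
Homology commutes with localization. So for a fixed $w\in\omega_1$ with $f(w)\ne0$, the class of $t^h\otimes w$ comes from $H_S(\u,\omega)$ for all large $h$. Thus $f_\nu$ is nonzero on $H_S(\u,\omega)$ for all large $\nu$.

We use the two spectral sequences of \cite[Chapter V]{kv} that converge to $\Ext_{\q,L\cap K}$. The first has terms $\Ext^a_{\l,L\cap K}(H_b(\u,Y),Z_\nu)$, and gives an edge map
\[
\Ext^S_{\q,L\cap K}(Y,Z_\nu)\to\Hom_{\l,L\cap K}(H_S(\u,Y),Z_\nu),
\]
natural in $Y$. This map is bijective for $Y=\omega_t$. Lift $f_\nu$ and restrict to $\omega$. We find $\Ext^S_{\q,L\cap K}(\omega,Z_\nu)\ne0$ for large $\nu$.

The second has terms $\Ext^a(\omega,\Gamma^b\operatorname{pro}Z_\nu)$. For large $\nu$ we are in the good range, so only $b=S$ contributes. Hence
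\[
\Hom\bigl(\omega,\cR(\C_\nu^\eta,\pi_1)\boxtimes\cR(\C_\nu^\eta,\pi_1')\bigr)=\Ext^S_{\q,L\cap K}(\omega,Z_\nu)\ne0.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{t:main}}

Let $R$ be the relation defined by conditions (i) and (ii) of the theorem. Suppose that $D(\sigma^0)$ has $h$ rows, so that $h\le k$. By Theorem \ref{t:bv}, we have $u_R(\sigma)=k-h+1$, while $d_R(\sigma)$ is $1$ if $h=k$ and $0$ otherwise. Thus $R$ is conservative.

Let $o(\pi)$ be the multiset of the entries of $\pi$ that are not in $\Sigma$. For a multiset $o$, the set $\cC(o)$ of all irreducible $\pi$ with $o(\pi)=o$ is closed for both $R$ and $R_\theta$. We prove that $R=R_\theta$ on $\cC(o)$ by induction on the size of $o$. By Lemma \ref{l:cons}, one inclusion suffices on any subset that is closed for both relations.

\subsection{Base step}

Let $o=\varnothing$ and $(\pi,\pi')\in R_\theta$. Let $E$ be a product of functors $E_c$ with $c\pm\frac12\in\Sigma$. By Proposition \ref{p:key}, $E\pi'$ is a quotient of $\Theta(E\pi)$. So $E\pi=0$ implies $E\pi'=0$, and the converse holds by symmetry. By Lemma \ref{l:column}, $T(\pi')$ is $T(\pi)$ with the column $\Sigma$ attached.

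Consider $n\times m$ matrices $x$ and $y$ supported at the positions with $\epsilon_i=\epsilon_j'$ and $\epsilon_i\ne\epsilon'_j$, respectively. By \eqref{eq:fock}, the two moment maps of the Fock model send $(x,y)$ to $x\,{}^ty$ and ${}^tx\,y$. The bound of Loke--Ma \cite[Theorem B]{lm}, valid for every irreducible $\pi$, reads
\[
\AV(\Theta(\pi))\subset\{{}^tx\,y : x\,{}^ty\in\AV(\pi^\vee)\}.
\]
Also $\AV(\pi^\vee)={}^t\!\AV(\pi)$, since $\pi^\vee\cong\pi^\iota$. So an element $\xi'$ with diagram $D(\pi')$ can be written as $\xi'={}^tx\,y$ with $\xi=y\,{}^tx\in\AV(\pi)$.

Since $\xi'$ has $k$ Jordan blocks, it has rank $n$. Therefore the even map ${}^tx$ is an isomorphism of $\C^n$ onto the image of $\xi'$, and it intertwines $\xi$ with $\xi'$. The diagram of $\xi$ is thus $D(\pi')$ with the last box of each row deleted. This diagram has the shape of $T(\pi)$, so the orbit of $\xi$ has the dimension of $\AV(\pi)$. Hence the diagram is $D(\pi)$. This shows $R_\theta\subset R$, and so $R_\theta=R$ on $\cC(\varnothing)$.

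\subsection{Inductive step}

By the base step, condition (ii) says that the cores correspond under the theta lifting. So $R$, like $R_\theta$, is invariant under the symmetry \eqref{eq:dual}, which negates all entries.

Let $o\ne\varnothing$. After applying this symmetry if necessary, we can choose $a\in o$ such that $o$ does not meet $a+\Z_{>0}$, and either $a\notin\Lambda$ or $a>\frac k2$. For $h\ge0$, let $o_h$ be obtained from $o$ by replacing one $a$ by $a+h$, and put $\cC_h=\cC(o_h)$. For $h\ge1$, Lemma \ref{l:wall} applies to
\[
E=E_{a+h-1/2}:\cC_h\to\cC_{h-1}\cup\{0\}.
\]
Since $a+h-\frac12\ne\pm\frac k2$, this functor commutes with theta lifts in both directions.

Let $(\tilde\pi,\tilde\pi')\in R_\theta$ be a pair in $\cC_h$. Then $E\tilde\pi'$ is a quotient of $\Theta(E\tilde\pi)$, and $E\tilde\pi$ is a quotient of $\Theta(E\tilde\pi')$. So these two representations are either both zero or form a pair in $R_\theta$. Every pair $(\pi,\pi')\in R_\theta$ in $\cC_{h-1}$ arises in this way. Indeed, if $\pi=E\tilde\pi$, then $E\Theta(\tilde\pi)=\Theta(\pi)\ne0$, and we may take $\tilde\pi'=\theta(\tilde\pi)$.

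By Lemma \ref{l:wall}(ii), $E$ also sends a pair in $R$ to a pair in $R$ whenever both images are nonzero. This has two consequences. First, equality of the relations on $\cC_1$ implies $R_\theta\subset R$ on $\cC_0$, which suffices. Second, the sets $\cC_h$ with $h\ge1$ are identified with one another by moving the entry $a+h$, compatibly with both relations. So we may work on $\cC_1$ and, for any given pair, take $h$ as large as we wish.

Write $\cC_1=\cC^\cA\sqcup\cC^\cS$ according as the entry $a+1$ occurs in $\cA$ or in $\cS$. Both parts are closed for $R$.

Suppose that $(\pi,\pi')\in R_\theta$ and that one member lies in $\cC^\cA$, with the pair $\{a+1,b\}$. Take $h$ large and apply Proposition \ref{p:par} to that member. We find that both members contain this pair, and that removing it gives $(\pi_1,\pi_1')\in R_\theta$. By induction $(\pi_1,\pi_1')\in R$. The removed pair is not part of the core, so $(\pi,\pi')\in R$. Thus both parts are closed for $R_\theta$, and $R_\theta\subset R$ on $\cC^\cA$.

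Finally let $(\pi,\pi')\in R$ be a pair in $\cC^\cS$. Then $\cS$ and $\cS'$ begin with the same term $(a+1,\eta)$. Removing it gives $(\pi_1,\pi_1')\in R$, which lies in $R_\theta$ by induction. The representations in $\cC_h$ attached to $\pi$ and $\pi'$ are $\cR(\C_{a+h}^\eta,\pi_1)$ and $\cR(\C_{a+h}^\eta,\pi_1')$ for large $h$. They correspond by Proposition \ref{p:coh}. Thus $R\subset R_\theta$ on $\cC^\cS$.

By Lemma \ref{l:cons}, the relations agree on both parts. This completes the proof of Theorem \ref{t:main}.

\section{Proof of Theorem \ref{t:aq}}

Fix integers $t_1>\dots>t_u>0>t_{u+1}>\dots>t_l$. Let $\cE_N$ be obtained from $\cE$ by replacing each $\lambda_j$ by $\lambda_j+Nt_j$, and let $\cE_N'$ be the sequence attached to it.

\subsection{Reduction to large $N$}

We can pass from $\cE_N$ to $\cE$ through weakly fair sequences by steps of two kinds. A step lowers by one the centers of the first $j$ blocks, with $j\le u$, or raises by one the centers of the blocks $j,\dots,l$, with $j>u$. The same steps lead from $\cE_N'$ to $\cE'$ through weakly fair sequences.

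On both groups, the first kind of step is realized by tensoring with the $e$-th exterior power of the dual standard representation, $e=n_1+\dots+n_j$, and projecting to the new infinitesimal character. This is the translation principle in the weakly fair range (see \cite{trapa}). To check it, let $\mu=(1^e,0,\dots,0)$, let $\lambda$ be the new weight, and let $\nu$ be the highest weight of an $\l$-constituent of the exterior power. Then
\[
\|\lambda+\mu+\nu+\rho_\l\|^2-\|\lambda+\rho_\l\|^2=2\langle\lambda,\mu+\nu\rangle+2\langle\rho_\l,\nu\rangle+\|\mu+\nu\|^2
\]
is positive unless $\nu=-\mu$. So only that constituent survives the projection. The second kind of step is dual to the first.

The hypothesis $n_j\le k+2|\lambda_j|$ says that the segments of $\cE$ lie above $-\frac k2$ for $j\le u$ and below $\frac k2$ for $j>u$. So no step lowers an entry $-\frac{k-1}2$ or raises an entry $\frac{k-1}2$. All intermediate representations of $G$ are nonzero, hence irreducible. By Corollary \ref{c:wedge}, it suffices to prove the theorem for $\pi=\nA(\cE_N)$ with $N$ large.

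\subsection{The case of large $N$}

Here $\cE_N$ and $\cE_N'$ are in the good range, and the core of $\pi$ is empty. If $r_0,s_0\ge0$, the core of $\nA(\cE_N')$ is the trivial representation of $\U(r_0,s_0)$. So Theorem \ref{t:main} gives $\theta_{r,s}(\pi)=\nA(\cE_N')$ in all cases. It remains to show that $\Theta(\pi)$ has no other composition factor.

Let $\sigma$ be a composition factor. Its entries fill the segments $\Delta_1,\dots,\Delta_l$ of $\cE_N$ and $\Delta_0=\Sigma$. Put $t_0=0$. Below, $O(1)$ is bounded independently of $N$ and $\sigma$. By the formula for lowest $K$-types \cite[Chapter 6]{vogan}, a lowest $K'$-type of $\sigma$ has highest weight $\mu'=N\mu_0'+O(1)$, where $\mu_0'$ has the following coordinates.
\begin{itemize}
\item A term of the parameter with entry in $\Delta_j$ contributes $t_j$ to the $\U(r)$-part or the $\U(s)$-part, according to its sign.
\item A pair joining $\Delta_i$ and $\Delta_j$ contributes $\frac12(t_i+t_j)$ to both parts.
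\end{itemize}
Let $t$ be the dominant weight of $K$ with coordinate $t_j$ on the $j$-th block. Then $\|\mu_0'\|\le\|t\|$, with equality only if no pair joins different segments.

Write $\mu_0'=(\alpha,0,\delta;\gamma,0,\beta)$, where $\alpha,\gamma$ list the positive coordinates and $\beta,\delta$ the negative ones. By \cite[\S 3]{howe}, the $\mu'$-isotypic part of $\omega$ is generated under $\g$ by its $K'$-harmonics. By \cite{kave}, these harmonics are, as a $K$-module, a multiple of the tensor product of two $K$-types with highest weights
\[
N(\alpha,0;0,\delta)+O(1)\qquad\text{and}\qquad N(0,\beta;\gamma,0)+O(1).
\]
Since $\omega$ maps onto $\pi\boxtimes\Theta(\pi)$, this tensor product contains a $K$-type $\mu$ of $\pi$. Put $\nu_0=(\alpha,0;0,\delta)+(0,\beta;\gamma,0)$. Then $\|\nu_0\|\le\|\mu_0'\|$ and $\langle\mu,t\rangle\le N\langle\nu_0,t\rangle+O(1)$.

On the other hand, every $K$-type of $\pi$ is $Nt+O(1)$ plus a sum of roots of $\u$, so $\langle\mu,t\rangle\ge N\|t\|^2-O(1)$. There are finitely many possibilities for $\mu_0'$. Hence, for large $N$,
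\[
\|t\|^2\le\langle\nu_0,t\rangle,\qquad\|\nu_0\|\le\|\mu_0'\|\le\|t\|.
\]
Thus $\nu_0=t$, and all these inequalities are equalities. So no pair joins different segments, and no cancellation occurs in the sum defining $\nu_0$. It follows that
\[
\sigma=\cR(\sigma_1,\dots,\sigma_u,\sigma_0,\sigma_{u+1},\dots,\sigma_l),
\]
where $\sigma_j$ has infinitesimal character $\Delta_j$ and the signature prescribed by $\cE_N'$.

Suppose that $c\pm\frac12$ lie in the same segment $\Delta_j$. Then $E_c\pi=0$, so $E_c\sigma=0$ by Proposition \ref{p:key}. Translation commutes with cohomological induction in the good range, so $E_c\sigma_j=0$. Thus $\sigma_j$ is killed by every translation to a wall and is finite-dimensional. Its infinitesimal character forces it to be a power of $\det$. Therefore $\sigma=\nA(\cE_N')=\theta_{r,s}(\pi)$.

Finally, $\theta(\pi)$ occurs only once in $\Theta(\pi)$. This holds for all dual pairs by Geng--Wu \cite{gw}, and can be seen as follows. Let $\mu'$ now be a $K'$-type of minimal degree in $\Theta(\pi)$, and let $\mu$ be the $K$-type matched with it in the joint harmonics. By \cite[\S 4]{howe}, the image of these joint harmonics generates the $\mu'$-isotypic part of $\pi\boxtimes\Theta(\pi)$ under $\g$, and the $\mu$-isotypic part under $\g'$. The first statement gives $[\Theta(\pi):\mu']\le[\pi:\mu]$. The second, applied to the quotient $\pi\boxtimes\theta(\pi)$, gives $[\pi:\mu]\le[\theta(\pi):\mu']$. So $\theta(\pi)$ cannot occur twice. This completes the proof of Theorem \ref{t:aq}.

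\end{document}
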